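\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}

\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\x{\bm{x}}
\def\y{\bm{y}}
\def\z{\bm{z}}
\def\h{\bm{h}}
\def\bl{\bm{l}}
\def\bv{\bm{v}}
\def\cN{\mathscr N}
\def\cL{\mathscr L}
\def\cX{\mathscr X}
\def\cE{\mathscr E}
\def\eps{\epsilon}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cov}{det}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\title[Rational points on biquadratic hypersurfaces]{The density of rational points on biquadratic hypersurfaces in few variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Manin--Peyre conjecture for every smooth hypersurface of bidegree $(2,2)$ in $\P^{m-1}\times\P^{n-1}$ over $\Q$ with $m\ge 8$ and $n\ge 9$.
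The main tool is a mean value estimate for quadratic exponential sums which remains sharp when the coefficients of the form are large.
\end{abstract}

\maketitle

\section{Introduction}

Let $F(\x,\y)$ be an integral form of bidegree $(2,2)$ in $\x=(x_1,\dots,x_m)$ and $\y=(y_1,\dots,y_n)$, such that $F=0$ defines a smooth hypersurface $V\subset\P^{m-1}\times\P^{n-1}$.
Let $U\subset V$ be the open set on which the quadratic forms $F(\x,\cdot)$ and $F(\cdot,\y)$ are both non-singular.
A rational point represented by primitive integer vectors has anticanonical height $|\x|^{m-2}|\y|^{n-2}$, where $|\cdot|$ is the maximum norm.
We write $N(U,B)$ for the number of points of $U(\Q)$ of height at most $B$.

When $m$ and $n$ are not too small, the conjecture of Manin \cite{FMT} and Peyre \cite{Peyre} takes the form
\begin{equation}\label{manin}
N(U,B)\sim c_V B\log B,\qquad c_V=\frac{\sigma_\infty\prod_p\sigma_p}{4\zeta(m-2)\zeta(n-2)}.
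\end{equation}
Here $\sigma_p$ is the $p$-adic density of solutions of $F=0$, and $\sigma_\infty$ is the real density in $[-1,1]^{m+n}$.
That $c_V$ is Peyre's constant is checked in \cite[Section 3]{Schindler}.
Schindler \cite{Schindler} proved this formula, on a suitable open set, for $\min(m,n)>193$, and Browning and Hu \cite{BH} proved it for $m=n\ge 36$.
Much more is known for diagonal equations $\sum c_ix_i^2y_i^2=0$, by work of Blomer and Br\"udern \cite{BB} and of Browning and Verzobio \cite{BV}, but these define singular hypersurfaces.
Our main result is the following.

\begin{theorem}\label{main}
Let $V\subset\P^{m-1}\times\P^{n-1}$ be any smooth hypersurface of bidegree $(2,2)$ over $\Q$. If $m\ge 8$ and $n\ge 9$, then
$$N(U,B)=(c_V+o(1))B\log B .$$
If $m=n=8$, then $(c_V+o(1))B\log B\le N(U,B)\ll_{F,\eps}B^{1+\eps}$ for every $\eps>0$.
\end{theorem}

We do not obtain the asymptotic formula when $m=n=8$.

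As in \cite{BH}, we fix $\x$ and count the zeros of the quadratic form $F(\x,\cdot)$.
In \cite{BH} this is done in a range contained in $|\x|\le|\y|^{1/3}$, and the remaining points are handled by Weyl differencing in both sets of variables.
We shall count fibre by fibre in the whole range $|\x|\le|\y|$, so we must deal with forms whose coefficients are as large as the square of the variables.

Let $Q(\y)=\frac12\y^TM\y$ be a non-singular integral quadratic form in $n$ variables.
Let $\lambda_1\ge\dots\ge\lambda_n$ be the singular values of the symmetric integer matrix $M$, let $d_1\mid\dots\mid d_n$ be its elementary divisors, and put $\mu_i=d_i/\lambda_i$ and $\|M\|=\lambda_1$.
For $w\in C_c^\infty(\R^n)$ and $Y\ge1$ set
$$S(\alpha)=\sum_{\y\in\Z^n}w(\y/Y)e(\alpha Q(\y)),$$
where $e(t)=\exp(2\pi it)$.

\begin{theorem}\label{mean}
Let $n\ge 8$ and $\eps>0$. Then
$$\int_0^1|S(\alpha)|\,d\alpha\ll(\|M\|Y)^\eps\left(Y^{n-4}+\mu_5Y^{n-2}\right),$$
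with an implied constant depending at most on $n$, $w$ and $\eps$.
\end{theorem}

The integral bounds the weighted number of zeros of $Q$, for which Heath-Brown \cite[Theorem 2]{HB} has the uniform estimate $O(Y^{n-2+\eps})$.
A typical form has $\mu_5$ of order $\|M\|^{-1}$, so Theorem \ref{mean} saves the expected factor $\|M\|$ as long as $\|M\|\le Y^2$.
The term $Y^{n-4}$ accounts for forms $Q_1+TQ_2$, which vanish at the common zeros of $Q_1$ and $Q_2$ however large $T$ is.
For $n\le7$ this term is smaller than the square-root size $Y^{n/2}$ of $S(\alpha)$, so eight variables is the natural limit of our approach.

The proof of Theorem \ref{mean} uses the height function on lattices of Eskin, Margulis and Mozes \cite{EMM}, with weights in the manner of Benoist and Quint \cite{BQ}.
Averaging inequalities for such functions were applied to quadratic exponential sums by Buterus, G\"otze, Hille and Margulis \cite{BGHM}, and the idea of setting aside some exceptional rational subspaces appears in \cite{EMM2}.
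Those averages are taken over real groups.
We average instead over the substitutions $\alpha\mapsto(\alpha+a)/p$, with both $a$ and the prime $p$ varying.
The size of $M$ is then almost irrelevant, and the average over $p$ doubles the saving.

\section{Preliminaries}

We write $\|\cdot\|$ for the Euclidean norm and the associated operator norm. The value of $\eps$ may change from line to line.
In this section and the next, $M$ is as above and implied constants do not depend on it.

For any integer matrix $A$, we have $g\mid d_{\kappa+1}(A)$ if and only if $A$ is congruent modulo $g$ to an integer matrix of rank at most $\kappa$.
Likewise $\lambda_{\kappa+1}(A)$ is the distance from $A$ to the real matrices of rank at most $\kappa$.
It follows that if $A'$ is obtained from $A$ by deleting a total of $\rho$ rows and columns, then
\begin{equation}\label{interlace}
\lambda_i(A')\ge\lambda_{i+\rho}(A),\qquad d_i(A')\mid d_{i+\rho}(A).
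\end{equation}
Note also that $\mu_1\le\dots\le\mu_n$ and $\prod_i\mu_i=1$.

For $Y\ge1$ and $\alpha\in\R$ we equip $\R^{2n}$ with the norm given by
$$\|(\h,\bl)\|_{Y,\alpha}^2=Y^{-2}\|\h\|^2+Y^2\|\bl-\alpha M\h\|^2 .$$
The letter $W$ will always denote a primitive sublattice of $\Z^{2n}$, and $\cov_{Y,\alpha}W$ its covolume for this norm. The zero lattice has covolume $1$.
We have (see \cite[Lemma 5.6]{EMM})
\begin{equation}\label{submod}
\cov_{Y,\alpha}(W\cap W')\,\cov_{Y,\alpha}(W+W')\le\cov_{Y,\alpha}W\,\cov_{Y,\alpha}W',
\end{equation}
where $W+W'$ stands for the smallest primitive lattice containing $W$ and $W'$.
Since $M$ is symmetric, the map $(\h,\bl)\mapsto(\h/Y,Y(\bl-\alpha M\h))$ preserves the alternating form $\h\cdot\bl'-\bl\cdot\h'$.
Hence, if $W^\perp\subset\Z^{2n}$ is the orthogonal complement for this form, then
\begin{equation}\label{dual}
\cov_{Y,\alpha}W^\perp=\cov_{Y,\alpha}W .
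\end{equation}
Put
$$\cN(Y,\alpha)=\max_W\,(\cov_{Y,\alpha}W)^{-1}.$$
Non-zero integer vectors have norm at least $1/Y$, so $1\le\cN(Y,\alpha)\ll Y^{2n}$.

\begin{lemma}\label{weyl}
We have $S(\alpha)\ll Y^{n/2}\cN(Y,\alpha)^{1/2}$.
\end{lemma}

\begin{proof}
Expand $|S(\alpha)|^2$, write the two variables as $\y+\h$ and $\y$, where $\|\h\|\ll Y$, and apply Poisson summation in $\y$. This gives
$$|S(\alpha)|^2\ll Y^n\sum_{(\h,\bl)\in\Z^{2n}}\left(1+\|(\h,\bl)\|_{Y,\alpha}\right)^{-2n-1}.$$
If $s_1,\dots,s_{2n}$ are the successive minima, the number of vectors of norm at most $R\ge1$ is
$\ll\prod_i(1+R/s_i)\ll R^{2n}\prod_{s_i\le1}s_i^{-1}\le R^{2n}\cN(Y,\alpha)$.
\end{proof}

For $\gcd(a,q)=1$ and $u\in\R$, the same differencing gives the standard bounds
\begin{equation}\label{gauss}
\begin{split}
G(q,a)&:=q^{-n}\sum_{\y\bmod q}e(aQ(\y)/q)\ll\prod_{i=1}^n\left(\frac{\gcd(q,d_i)}q\right)^{1/2},\\
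I(u)&:=\int_{\R^n}w(\y)e(uQ(\y))\,d\y\ll\prod_{i=1}^n(1+|u|\lambda_i)^{-1/2}.
\end{split}
\end{equation}
We shall need to sum such products with their first few factors removed.

\begin{lemma}\label{theta}
Let $4/9\le s\le1/2$ and $0\le\rho\le n-5$, and put
$$\Theta_\rho=\sum_{q\ge1}q\prod_{i>\rho}\left(\frac{\gcd(q,d_i)}q\right)^s\int_\R\prod_{i>\rho}(1+|u|\lambda_i)^{-s}\,du .$$
Then $\Theta_\rho\ll\|M\|^\eps\mu_{\rho+1}^s\mu_{\rho+2}^s\mu_{\rho+3}^{1-2s}$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_{\rho+1}^s\lambda_{\rho+2}^s\lambda_{\rho+3}^{1-2s}$.
As $1-2s\le s$ and $5s>2$, the integrand is at most $\min(1,|u\lambda|^{-1},|u\lambda_n|^{-2})$.
Since $\lambda_n\ge\|M\|^{1-n}$, the integral is $O(\lambda^{-1}\log(2\|M\|))$.

The summand is multiplicative in $q$. If $p\nmid\det M$, its value at $p^k$ is at most $p^{-11k/9}$, so these primes contribute $O(1)$.
If $p\mid\det M$, its value at $p^k$ is at most the $p$-part of $d_{\rho+1}^sd_{\rho+2}^sd_{\rho+3}^{1-2s}$, and it decreases geometrically once $k\ge v_p(\det M)$.
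The lemma follows from the divisor bound.
\end{proof}

\section{Proof of Theorem \ref{mean}}

By Lemma \ref{weyl}, Theorem \ref{mean} is a consequence of the case $s=1/2$ of the following more precise statement.

\begin{lemma}\label{moment}
Let $n\ge8$, $4/9\le s\le1/2$ and $\gamma=\max(0,ns-4)$. Then
$$\int_0^1\cN(Y,\alpha)^s\,d\alpha\ll(\|M\|Y)^\eps\left(Y^\gamma+\mu_7Y^{ns-2}\right).$$
When $s=1/2$, one may replace $\mu_7$ by
$$\mu_3+Y^{-1/2}(\mu_3\mu_4)^{1/2}+Y^{-3/2}(\mu_4\mu_5)^{1/2}.$$
\end{lemma}

Put $\chi=(\gamma+2)/s=\max(2/s,n-2/s)$, and let $\nu$ be the least integer greater than $\chi$.
Then $\max(5,n-4)\le\nu\le n-3$, and $\nu=n-3$ if $s=1/2$.
For $\beta\in\Q$ let $\cL_\beta=\{(\h,\beta M\h):\h\in\Q^n\}$. We call $W$ \textit{special} if
$$2\rk(W\cap\cL_\beta)-\rk W\ge\nu$$
for some $\beta\in\Q$. Special lattices play the role of the major arcs, and we estimate their contribution directly. Let
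$$\psi(Y)=\int_0^1\max_{W\text{ special}}(\cov_{Y,\alpha}W)^{-s}\,d\alpha .$$

\begin{lemma}\label{special}
With $b_\rho=\min(n,2n-2\rho-\nu)$, we have
$$\psi(Y)\ll\sum_{\rho=0}^{n-\nu}Y^{sb_\rho-2}\Theta_\rho .$$
\end{lemma}

\begin{proof}
Let $W$ be special for $\beta=a/q$, written in lowest terms, and put $\alpha=\beta+u/Y^2$, $r=\rk W$ and $r_0=\rk(W\cap\cL_\beta)$.
As $\cL_\beta$ is Lagrangian, replacing $W$ by $W^\perp$ changes $(r,r_0)$ into $(2n-r,n-r+r_0)$, which preserves $2r_0-r$.
By \eqref{dual} we may therefore assume that $r\le n$.

Let $J\subset\R^n$ be spanned by the vectors $\bl-\beta M\h$ with $(\h,\bl)\in W$. It has dimension $j=r-r_0$.
Let $W_1$ be the set of vectors of $W$ with $\h=\bm 0$. It has rank $t\le j$ and covolume at least $Y^t$.
The projection $\Gamma\subset\Z^n$ of $W$ to the coordinates $\h$ has rank $k=r-t$.
Put $\rho=j+n-k=n-r_0+t$. Then
$$0\le\rho\le n-(2r_0-r)\le n-\nu,\qquad k-t=2n-2\rho-(2r_0-r),$$
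and in particular $k-t\le b_\rho$.

The covolume of $W$ is the product of that of $W_1$ and that of $\Gamma$ for the quotient norm.
If $\pi$ is the orthogonal projection with kernel $J$, the square of the quotient norm of $\h$ is at least $Y^{-2}(\|\h\|^2+u^2\|\pi M\h\|^2)$.
In suitable orthonormal bases, the restriction of $\pi M$ to the span of $\Gamma$ is obtained from $M$ by deleting $j$ rows and $n-k$ columns.
So \eqref{interlace} gives
$$\cov_{Y,\alpha}W\ge Y^{t-k}\det\Gamma\prod_{i>\rho}(1+u^2\lambda_i^2)^{1/2},$$
where $\det\Gamma$ is the Euclidean covolume.

Next let $\Gamma'$ be the set of integer points in the span of $\Gamma$, and let $\pi':\Z^n\to\Z^{n-j}$ be a surjection with kernel $\Z^n\cap J$.
For $\h\in\Gamma$ we have $\beta M\h\in\Z^n+J$, whence $\pi'M\h\equiv\bm0\pmod q$.
Thus $[\Gamma':\Gamma]$ is at least the cardinality of the image of $\pi'M\Gamma'$ modulo $q$.
Applying \eqref{interlace} in suitable bases of $\Z^n$, we obtain
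$$\det\Gamma\ge[\Gamma':\Gamma]\ge\prod_{i>\rho}\frac q{\gcd(q,d_i)}.$$
Altogether
$$(\cov_{Y,\alpha}W)^{-1}\ll Y^{b_\rho}\prod_{i>\rho}\frac{\gcd(q,d_i)}{q(1+|u|\lambda_i)}.$$
The right-hand side depends on $W$ only through $\rho$ and $\beta$.
We raise it to the power $s$, sum over $\rho$ and over all $\beta\in\Q$, and integrate over $0\le\alpha\le1$.
\end{proof}

We turn to the other lattices. Fix $Y_0\ge1$ and $0<\eps<1$, and put
$$P=\|M\|Y_0,\qquad K=P^\eps,\qquad\omega=(3K)^n.$$
In proving Lemma \ref{moment} for $Y=Y_0$ we may assume that $P$ is large in terms of $n$ and $\eps$. For $W$ of rank $r$ let
$$f_W(Y,\alpha)=\frac{\omega^{-r(2n-r)}}{\cov_{Y,\alpha}W},$$
and put
$$f(Y,\alpha)=\max_Wf_W(Y,\alpha),\qquad\phi(Y)=\int_0^1f(Y,\alpha)^s\,d\alpha .$$
Then $1\le f\le\cN\le\omega^{n^2}f$. The next lemma is the heart of the argument.

\begin{lemma}\label{step}
For $1\le Y\le Y_0$ we have
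$$\phi(K^{1/2}Y)\ll K^{\gamma/2}(\log P)\,\phi(Y)+\psi(K^{1/2}Y).$$
\end{lemma}

\begin{proof}
Let $\mathscr P$ be the set of primes $K<p\le2K$ not dividing $\det M$, so that $\#\mathscr P\gg K/\log P$.
Multiplying $Y$ by a number between $1$ and $2$ changes $\phi$ and $\psi$ by bounded factors. Hence
\begin{equation}\label{unfold}
\phi(K^{1/2}Y)\ll\int_0^1\frac1{\#\mathscr P}\sum_{p\in\mathscr P}\frac1p\sum_{a=0}^{p-1}f\Big(p^{1/2}Y,\frac{\alpha+a}p\Big)^s\,d\alpha .
\end{equation}
Fix $\alpha\in[0,1]$, and let $\mathscr W$ be the set of $W$ with $f_W(Y,\alpha)\ge(2K)^{-n}f(Y,\alpha)$.
It contains at most one lattice of each rank. Indeed, for two distinct such lattices of equal rank, \eqref{submod} would give
$$f_{W\cap W'}f_{W+W'}\ge\omega^2f_Wf_{W'}>f^2 .$$

The map $T(\h,\bl)=(\h,p\bl-aM\h)$ sends $\Z^{2n}$ onto the lattice defined by $\bl+aM\h\equiv\bm0\pmod p$, and
$$\|(\h,\bl)\|_{p^{1/2}Y,(\alpha+a)/p}=p^{-1/2}\|T(\h,\bl)\|_{Y,\alpha}.$$
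Moreover $T\cL_\beta=\cL_{p\beta-a}$. So $W\mapsto\widetilde W=\Z^{2n}\cap T^{-1}W$ is a permutation of the primitive sublattices which preserves the rank and the property of being special.
Let $r=\rk W$, and let $r(p,a)$ be the dimension of the kernel of $(\h,\bl)\mapsto\bl+aM\h$ on $W/pW$.
Then $T\widetilde W$ has index $p^{r-r(p,a)}$ in $W$, and so
$$f_{\widetilde W}\Big(p^{1/2}Y,\frac{\alpha+a}p\Big)=p^{r(p,a)-r/2}f_W(Y,\alpha).$$
Both $r(p,a)$ and $r-r(p,a)$ lie in $[0,n]$, so the exponent has absolute value at most $n/2$.
It follows that a lattice $W$ maximising the left-hand side belongs to $\mathscr W$.
Special maximisers contribute $O(\psi(K^{1/2}Y))$ to \eqref{unfold}.
It is therefore enough to show that each non-special $W\in\mathscr W$ satisfies
\begin{equation}\label{average}
\frac1{\#\mathscr P}\sum_{p\in\mathscr P}\frac1p\sum_{a=0}^{p-1}p^{s(r(p,a)-r/2)}\ll K^{\gamma/2}\log P .
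\end{equation}

We claim that for all but $O(1)$ primes $p\in\mathscr P$ we have $2r(p,a)-r\le\chi$ for every $a$.
Let $r_1$ be the least integer with $2r_1-r\ge\nu$. We may suppose that $r_1\le r$.
Since $\cov_{Y,\alpha}W\le(2K)^n$, the Euclidean covolume of $W$ is $P^{O(1)}$, and so $W$ has a basis with entries of size $P^{O(1)}$.
Let $H_1,H_2$ be the $n\times r$ matrices formed by its coordinates $\h$ and $\bl$ respectively.
As $M$ is invertible, the kernels of $H_2+zMH_1$ for two distinct $z\in\C$ intersect trivially.
Since $r_1>r/2$, there is at most one $z$ for which the kernel has dimension at least $r_1$.
Such a $z$ would be rational by uniqueness, and then $W$ would be special.
Hence the minors of $H_2+zMH_1$ of size $r-r_1+1$ have no common root.
By B\'ezout's identity and Cramer's rule, the ideal they generate in $\Z[z]$ contains a non-zero integer of size $P^{O(1)}$.
Any prime with $r(p,a)\ge r_1$ for some $a$ divides this integer, and since $p>P^\eps$ the claim follows.

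For $p\in\mathscr P$ the matrix $M$ is invertible modulo $p$, so in the same way at most one $a$ has $r(p,a)>r/2$.
The average over $a$ in \eqref{average} is thus at most $1+p^{s\chi/2-1}=1+p^{\gamma/2}$, except at $O(1)$ primes, where it is at most $1+p^{sn/2-1}$.
As $sn/2-2\le\gamma/2$, this proves \eqref{average}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{moment}]
Let $Y_j=Y_0K^{-j/2}$, and choose $j_0\le2/\eps$ with $1\le Y_{j_0}<K^{1/2}$. Then $\phi(Y_{j_0})\ll K^n$, and $j_0$ applications of Lemma \ref{step} give
$$\phi(Y_0)\ll(\log P)^{j_0}\Big(K^nY_0^\gamma+\sum_{j<j_0}(Y_0/Y_j)^\gamma\psi(Y_j)\Big).$$
The exponents in Lemma \ref{special} satisfy $sb_\rho-2\ge s\nu-2>\gamma$. Hence
$$\int_0^1\cN(Y_0,\alpha)^s\,d\alpha\ll P^{O_n(\eps)}\Big(Y_0^\gamma+\sum_{\rho=0}^{n-\nu}Y_0^{sb_\rho-2}\Theta_\rho\Big).$$
Here $\rho\le\min(4,n-5)$, so $\Theta_\rho\ll P^\eps\mu_7$ by Lemma \ref{theta}.
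If $s=1/2$ then $\rho\le3$, we have $(b_0,b_1,b_2,b_3)=(n,n,n-1,n-3)$, and $\Theta_\rho\ll P^\eps(\mu_{\rho+1}\mu_{\rho+2})^{1/2}$.
This proves Lemma \ref{moment}, and with it Theorem \ref{mean}.
\end{proof}

We shall also need to know when $\cN$ is nearly as large as possible.

\begin{lemma}\label{large}
Let $Y>1$ and $0<\theta<1$. If $\cN(Y,\alpha)\ge Y^{n-\theta}$, then there are a positive integer $q\le Y^\theta$ and an integer matrix $A$ with $\|q\alpha M-A\|\le Y^{\theta-2}$.
\end{lemma}

\begin{proof}
Take $W$ with $\cov_{Y,\alpha}W\le Y^{\theta-n}$, and define $t$, $k$ and $\Gamma$ as in the proof of Lemma \ref{special}.
Since $\cov_{Y,\alpha}W\ge Y^{t-k}$, we have $t=0$ and $k=n$.
So $W=\{(\h,A_0\h):\h\in\Gamma\}$ for a rational matrix $A_0$, and $A=qA_0$ is integral for $q=[\Z^n:\Gamma]$. The lemma follows from
$$\cov_{Y,\alpha}W=qY^{-n}\prod_{i=1}^n\left(1+Y^4\lambda_i(A_0-\alpha M)^2\right)^{1/2}.\qedhere$$
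\end{proof}

\section{Proof of Theorem \ref{main}}

From now on $m,n\ge8$, and implied constants may depend on $F$.
Write $F(\x,\y)=\frac12\y^TM(\x)\y$ with $M(\x)$ symmetric, and define the bilinear expression $M(\x;\bv)$ by
$$M(\x+\bv)=M(\x)+M(\x;\bv)+M(\bv).$$
Our first task is to show that the numbers $\mu_i(M(\x))$ occurring in Lemma \ref{moment} are seldom much larger than $|\x|^{-2}$.

\begin{lemma}\label{codim}
Let $A(\x)$ be a symmetric $N\times N$ matrix whose entries are forms of the same positive degree on $\C^m$.
Suppose that $\nabla_{\x}(\y^TA(\x)\y)\ne\bm0$ whenever $\x,\y\ne\bm0$ and $A(\x)\y=\bm0$.
Then the set $\{\x:\rk A(\x)\le\kappa\}$ has codimension at least $\min(m,N-\kappa)$.
\end{lemma}

\begin{proof}
Let $\x$ be a general point of a component $Z\ne\{\bm0\}$ of this set.
The rank of $A$ is constant on $Z$ near $\x$, so each $\y\in\ker A(\x)$ extends to a local section of $\ker A$ along $Z$.
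Differentiating $\y^TA\y=0$ along this section shows that $\nabla_{\x}(\y^TA(\x)\y)$ annihilates the tangent space of $Z$.
This gradient is thus given by $\operatorname{codim}Z$ quadratic forms on $\ker A(\x)$.
They have no common non-trivial zero, so $\operatorname{codim}Z\ge N-\kappa$.
\end{proof}

As $V$ is smooth, the lemma applies to $M(\x)$. So $Z_\kappa=\{\x:\rk M(\x)\le\kappa\}$ has codimension at least $\min(m,n-\kappa)\ge8-\kappa$, and $\det M(\x)$ is not identically zero.
By symmetry it follows that $U$ is dense in the irreducible variety $V$.

For $X\ge1$ let $\cX$ be the set of $\x\in\Z^m$ with $|\x|\le X$ and $\det M(\x)\ne0$.
For $\x\in\cX$ put $\Delta_i=X^2\mu_i(M(\x))$. Then $1\ll\Delta_1\le\dots\le\Delta_n$ and $\prod_i\Delta_i=X^{2n}$.
Hence $\Delta_{\kappa+1}\ll X^{2n/(n-\kappa)}$, and
\begin{equation}\label{trivial}
\Delta_3\ll X^{8/3},\quad\Delta_4\ll X^{16/5},\quad\Delta_5\ll X^4,\quad\Delta_4\Delta_5\ll X^{32/5}.
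\end{equation}

\begin{lemma}\label{tails}
Let $D>0$. The number of $\x\in\cX$ with $\Delta_{\kappa+1}\ge D$ is
\begin{enumerate}
\item[(i)] $O(X^{m+\eps}D^{-(8-\kappa)/16})$ if $\kappa=4$ or $6$;
\item[(ii)] $O(X^{m+\eps}(D^{-5k/6}+X^{-k}))$ if $(\kappa,k)=(2,3)$ or $(3,2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=d_{\kappa+1}(M(\x))$, and let $L$ be the power of two with $L\le X^2/\lambda_{\kappa+1}(M(\x))<2L$.
Then $gL\ge D/2$, and $L$ takes $O(X^\eps)$ values.

We begin with an elimination argument, as in the sieve of Ekedahl \cite{Ekedahl}.
Let $\Lambda\subset\Z^m$ be a fixed primitive lattice of rank $k$.
The closure of the image of $Z_\kappa$ in $(\Z^m/\Lambda)\otimes\C$ has codimension at least $8-\kappa-k$. Choose integral polynomials defining it.
By the Nullstellensatz, a fixed multiple of a fixed power of each of them lies in the ideal of $\Z[\x]$ generated by the minors of $M(\x)$ of size $\kappa+1$, and $g$ divides all these minors.
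So after discarding $O(X^{m-(8-\kappa-k)})$ points, $g$ divides a non-zero integer of size $O(X^{O(1)})$ which depends only on $\x+\Lambda$.
On each of the $O(X^{m-k})$ cosets that meet $\cX$, there are then $O(X^\eps)$ possibilities for $g$ and its divisors.

(i) Take $\Lambda=\Z\bv$ with $\det M(\bv)\ne0$, and put $\tau=(n-\kappa)/(2n)\ge(8-\kappa)/16$.
We may assume that $D^\tau\ll X$, since otherwise there is nothing to count. So the $O(X^{m-1})$ discarded points are acceptable.
Fix a coset $\x_0+\Lambda$ and the values of $g$ and $L$.
The polynomial $\det M(\x_0+t\bv)$ has degree $2n$ and leading coefficient $\det M(\bv)$.
For the integers $t$ in question it is divisible by $g^{n-\kappa}$ and is $O(X^{2n}L^{\kappa-n})$.
Factorising it over $\C$, we see that $t$ lies in one of $2n$ intervals of length $O(XL^{-\tau})$.
Factorising it over $\overline{\Q}_p$ for each $p\mid g$, we see that $t$ lies in one of $O(X^\eps)$ residue classes to a modulus $\gg g^\tau$.
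Each coset thus contributes $O(X^\eps(1+XD^{-\tau}))$, which proves (i).

(ii) It suffices to count primitive $\x$ with $X/2<|\x|\le X$.
Indeed $\mu_i(M(\x))$ is unchanged when $\x$ is scaled, so the total is then bounded by the dyadic sum
$$\sum_{X_0\le X}\frac X{X_0}X_0^{m+\eps}\left(D^{-5k/6}(X/X_0)^5+X_0^{-k}\right),$$
which is acceptable as $m\ge8$.

Consider the variety $\mathscr I$ of pairs $(\z,E)\in\P^{m-1}\times\mathrm{Gr}(n-\kappa,n)$ with $M(\z)E=0$, and let $\ell$ be the dimension of the ambient product.
We write $A|_E$ for the restriction to $E$ of the bilinear form with matrix $A$.
Call a $k$-dimensional subspace of $\C^m$ \textit{bad} for $(\z,E)$ if it contains a vector $\bv\ne\bm0$ with $\rk M(\z;\bv)|_E\le\kappa$. This is a closed condition.
For non-zero $\y\in E$ we have $\y^TM(\z;\bv)\y=2\bv\cdot\nabla_{\x}F(\z,\y)$, and this gradient is non-zero.
So Lemma \ref{codim} applies to $\bv\mapsto M(\z;\bv)|_E$, and the vectors $\bv$ above form a cone of codimension at least $8-2\kappa\ge k$.
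Hence a general subspace is not bad for a given point of $\mathscr I$.

Choose primitive lattices $\Lambda_1,\dots,\Lambda_{6\ell}$ of rank $k$ in succession, and let $\mathscr B_i\subset\mathscr I$ be the set where the span of $\Lambda_i$ is bad.
We can arrange that $\mathscr B_i$ contains no component of $\mathscr I$, or of any intersection of the preceding sets $\mathscr B_j$.
Then any $\ell+1$ of the $\mathscr B_i$ have empty intersection.
For each set of $\ell+1$ indices, the equations $M(\z)E=0$ and the vanishing of the minors of size $\kappa+1$ of $M(\z;\bv_i)|_E$, with $\bv_i\in\P(\Lambda_i)$, therefore define a projective scheme over $\Z$ with empty generic fibre.
Let $C$ be a positive integer that is zero on all these schemes, and put $c_p=v_p(C)+1$.

Now let $\x$ be one of the points to be counted.
The Smith normal form provides a primitive lattice $E\subset\Z^n$ of rank $n-\kappa$ with $M(\x)E\equiv0\pmod g$.
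There is also a real subspace $E_\infty$ of dimension $n-\kappa$ on which the map $M(\x)$ has norm at most $X^2/L$.
For a prime $p$ with $p^{c_p}\mid g$, call $i$ \textit{good at $p$} in the following cases.
\begin{itemize}
\item We have $p\nmid C$, and $\rk M(\x;\bv)|_E>\kappa$ for all non-zero $\bv\in\Lambda_i\otimes\overline{\F}_p$.
\item We have $p\mid C$, and for all $\bv\in\Lambda_i\setminus p\Lambda_i$ some minor of $M(\x;\bv)|_E$ of size $\kappa+1$ is not divisible by $p^{c_p}$.
\end{itemize}
If $L$ exceeds a large constant, call $i$ \textit{good at infinity} when
$$\lambda_{\kappa+1}(M(\x;\bv)|_{E_\infty})\ge cX\|\bv\|\quad\text{for all }\bv\in\Lambda_i\otimes\R,$$
where $c>0$ is a small constant.
At each of these places at most $\ell$ indices fail to be good, by the definition of $C$ at the primes and by compactness at infinity.
Let $g_i$ be the product of $p^{v_p(g)}$ over the primes at which $i$ is good.
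Let $L_i=L$ if $i$ is good at infinity, and $L_i=1$ otherwise.
Then $\prod_ig_iL_i\gg(gL)^{5\ell}$, so that $g_iL_i\gg D^{5/6}$ for some $i$.

We apply the elimination argument to each $\Lambda_i$, discarding $O(X^{m-3})$ points.
Fix $i$, a coset of $\Lambda_i$, and the values of $g_i$ and $L_i$. It remains to show that the number of $\x$ with these data is
\begin{equation}\label{coset}
\ll X^\eps\left(1+\frac X{g_iL_i}\right)^k .
\end{equation}
Let $\x\ne\x'$ be two of them, with $E$ and $E_\infty$ attached to $\x$.
Let $p\mid g_i$ and $b=v_p(g_i)$. Write $\x'=\x+p^a\bv$ with $\bv\in\Lambda_i\setminus p\Lambda_i$, and suppose that $a\ge c_p$. Then
\begin{equation}\label{hensel}
M(\x')|_E\equiv p^a\left(M(\x;\bv)+p^aM(\bv)\right)|_E\pmod{p^b}.
\end{equation}
The left-hand side is congruent to a matrix of rank at most $\kappa$. As $i$ is good at $p$, this forces $a\ge b-v_p(C)$.

Moreover our points occupy $O(1)$ classes modulo $p^{c_p}$. This is clear if $p\mid C$.
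If $p\nmid C$, the reduction of $\x$ is an isolated point of the locus $\rk M\le\kappa$ in $\x+\Lambda_i\otimes\overline{\F}_p$.
Otherwise the locus would contain a formal arc $\x+t^a\bv(t)$ with $a\ge1$ and $\bv(0)\ne\bm0$, and the expansion \eqref{hensel}, with $t$ in place of $p$, would give $\rk M(\x;\bv(0))|_E\le\kappa$.
By B\'ezout's theorem there are $O(1)$ isolated points.
Hence our points lie in $O(X^\eps)$ classes modulo $g_i/\gcd(g_i,C)$.

Finally, if $L_i>1$ and $\x'=\x+\bv$, then restriction to $E_\infty$ gives $cX\|\bv\|\le2X^2/L_i+O(\|\bv\|^2)$.
So either $\|\bv\|\gg X$ or $\|\bv\|\ll X/L_i$, and our points lie in $O(1)$ balls of radius $O(X/L_i)$. This proves \eqref{coset}.
\end{proof}

Put
$$\Xi(\x)=\Delta_3+X^{-0.49}(\Delta_3\Delta_4)^{1/2}+X^{-1.48}(\Delta_4\Delta_5)^{1/2}.$$
If $\x\in\cX$ and $Y\ge X^{0.99}$, Lemmas \ref{weyl} and \ref{moment} for the form $F(\x,\cdot)$ give
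\begin{equation}\label{fibre}
\int_0^1|S(\alpha)|\,d\alpha\ll Y^{n-4+\eps}+X^{-2}Y^{n-2+\eps}\,\Xi(\x).
\end{equation}

\begin{lemma}\label{holder}
For any $\cE\subset\cX$ we have
$$\sum_{\x\in\cE}\Xi(\x)\ll X^{m+\eps}\left(\#\cE/X^m\right)^{1/11}.$$
\end{lemma}

\begin{proof}
By H\"older's inequality it suffices to show that $\sum_{\x\in\cX}\Xi(\x)^{1.1}\ll X^{m+\eps}$. We use \eqref{trivial} and Lemma \ref{tails}.
There are $O(X^{m-3+\eps})$ points with $\Delta_3\ge X^{6/5}$, and they have $\Xi\ll X^{8/3}$.
There are $O(X^{m-2+\eps})$ points with $\Delta_3<X^{6/5}\le\Delta_4$, and they have $\Xi\ll X^{1.72}$.
Both contributions are acceptable.

We sort the other points into dyadic ranges $\Delta_4\asymp D_4\le X^{6/5}$ and $\Delta_5\asymp D_5\ll X^4$.
Each range contains $O(X^{m+\eps}\min(D_4^{-5/3},D_5^{-1/4}))$ points, at which
$$\Xi^{1.1}\ll D_4^{1.1}+X^{-1.62}(D_4D_5)^{0.55}.$$
The first term is acceptable. For the second we bound the minimum by $D_4^{-5/9}D_5^{-1/6}$, and note that $X^{-1.62}D_5^{0.39}\ll1$.
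\end{proof}

We can now apply the circle method. Fix smooth non-negative weights $w_1$ and $w_2$, compactly supported in $0<|\x|<1$ and $0<|\y|<1$ respectively, and let
$$N_0(X,Y)=\sum_{\x\in\cX}w_1(\x/X)\sum_{\substack{\y\in\Z^n\\F(\x,\y)=0}}w_2(\y/Y).$$
Let $\Omega$ be the Leray measure on the real hypersurface $F=0$, $\x,\y\ne\bm0$.
Put $\mathfrak J=\int w_1w_2\,d\Omega$ and $\mathfrak S=\prod_p\sigma_p$.

\begin{lemma}\label{boxes}
Fix $0<\xi\le10^{-6}$. Suppose that $X,Y\ge1$, and that either
\begin{enumerate}
\item[(a)] $n\ge9$ and $X\le Y^{1+\xi}$, or
\item[(b)] $n\ge8$ and $X\le Y^{1-\xi}$.
\end{enumerate}
Then for some $\delta=\delta(\xi)>0$ we have
$$N_0(X,Y)=\left(\mathfrak S\mathfrak J+O(X^{-\delta})\right)X^{m-2}Y^{n-2}.$$
\end{lemma}

\begin{proof}
We may assume that $Y$ is large. Put $\theta=1/100$.
Take $s=4/9$ and $\eta=10^{-4}$ in case (a), and $s=1/2-\xi/4$ and $\eta=\xi/1000$ in case (b). In both cases
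\begin{equation}\label{param}
\eta<\theta(1/2-s),\qquad X^2Y^{-2}\le X^2Y^{\gamma+2-ns}\le Y^{\eta/16}.
\end{equation}
We use the notation of the previous sections for $Q=F(\x,\cdot)$ and $w=w_2$. For $1\le R\le\infty$ let
$$\sigma(\x;R)=\sum_{q\le R}\ \sum_{\substack{a\bmod q\\\gcd(a,q)=1}}G(q,a)\int_{|u|\le R/X^2}I(u)\,du .$$
For $\x\in\cX$ we have
\begin{equation}\label{sigma}
\sigma(\x;R)\ll X^{-2+\eps}\,\Xi(\x),\qquad\sigma(\x;\infty)-\sigma(\x;R)\ll X^{-2}\Delta_7^{7/2}R^{-1}.
\end{equation}
The first bound comes from \eqref{gauss} and Lemma \ref{theta} with $\rho=0$ and exponent $1/2$.
The second comes from $G(q,a)\ll(d_7/q)^{7/2}$ and $I(u)\ll(1+|u|\lambda_7)^{-7/2}$.

Number the entries of $M(\x)$ as $M_1,\dots,M_{n^2}$.
Let $\cE$ consist of the $\x\in\cX$ with $\Delta_7>Y^\eta$ and, if $X>Y^{9/10}$, also of the zeros in $\cX$ of the non-zero quadratic forms $c_1M_i+c_2M_j+c_3M_k$ with integers $|c_1|,|c_2|,|c_3|\le Y^{2\theta}$.
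There are $O(Y^{6\theta}X^{m-1})$ points of the second kind, so Lemma \ref{tails} gives $\#\cE\ll X^{m+\eps}Y^{-\eta/8}$.
By \eqref{fibre}, \eqref{param}, \eqref{sigma} and Lemma \ref{holder},
\begin{equation}\label{exceptional}
\sum_{\x\in\cE}\left(\int_0^1|S(\alpha)|\,d\alpha+Y^{n-2}|\sigma(\x;\infty)|\right)\ll X^{m-2}Y^{n-2-\eta/100}.
\end{equation}

Now let $\x\in\cX\setminus\cE$, so that $d_1\ll Y^\eta$ and $\|M(\x)\|\ge X^2Y^{-\eta}$.
Put $R=Y^{2\theta}$. Let $\mathfrak M$ be the union, modulo $1$, of the disjoint intervals $|\alpha-a/q|\le R(XY)^{-2}$ with $q\le R$ and $\gcd(a,q)=1$, and let $\mathfrak m$ be its complement.

We claim that $\cN(Y,\alpha)<Y^{n-\theta}$ on $\mathfrak m$. If not, take $q$ and $A$ from Lemma \ref{large}.
The integers $c_{ij}=A_iM_j(\x)-A_jM_i(\x)$ are $O(X^2Y^{\theta-2})$.
So they are at most $Y^{2\theta}$ in absolute value, and they vanish if $X\le Y^{9/10}$.
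Suppose that $c_{ij}\ne0$. Since $Z_0$ has codimension greater than $2$, some form $M_k$ is not a linear combination of $M_i$ and $M_j$.
Then $c_{jk}M_i+c_{ki}M_j+c_{ij}M_k$ is a non-zero form vanishing at $\x$, contrary to $\x\notin\cE$.
Hence $A=\beta M(\x)$ with $d_1\beta\in\Z$.
But then $\beta/q$ has denominator $O(Y^{\theta+\eta})$ and $|\alpha-\beta/q|\le Y^{\theta+\eta}(XY)^{-2}$, so that $\alpha\in\mathfrak M$. This proves the claim.

Lemmas \ref{weyl} and \ref{moment}, together with \eqref{param}, now give
\begin{align*}
\int_{\mathfrak m}|S(\alpha)|\,d\alpha&\ll Y^{n/2+(n-\theta)(1/2-s)+\eps}\left(Y^\gamma+X^{-2}Y^{ns-2+\eta}\right)\\
&\ll X^{-2}Y^{n-2+\eta-\theta(1/2-s)+\eps}\ll X^{-2}Y^{n-2-\delta}.
\end{align*}
On $\mathfrak M$, splitting $\y$ into residue classes gives $S(a/q+u/Y^2)=Y^nG(q,a)I(u)+O(R^2Y^{n-1})$. So
$$\int_{\mathfrak M}S(\alpha)\,d\alpha=Y^{n-2}\sigma(\x;R)+O(R^5X^{-2}Y^{n-3}).$$
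Combining these estimates with \eqref{sigma} and \eqref{exceptional}, and decreasing $\delta$, we obtain
\begin{equation}\label{sumx}
N_0(X,Y)=Y^{n-2}\sum_{\x\in\cX}w_1(\x/X)\sigma(\x;\infty)+O(X^{m-2}Y^{n-2-\delta}).
\end{equation}

To evaluate the sum, let $R_1=X^{1/10}$. We may replace $\sigma(\x;\infty)$ by $\sigma(\x;R_1)$ at a total cost of $O(X^{m-2-\delta})$.
For this we use the second bound of \eqref{sigma} when $\Delta_7\le R_1^{1/7}$, and otherwise the first bound with Lemmas \ref{tails} and \ref{holder}.
We then restore the $O(X^{m-1})$ points with $\det M(\x)=0$, for which $\sigma(\x;R_1)\ll R_1^3X^{-2}$.
On splitting $\x$ into residue classes modulo $q$, the sum becomes
$$X^{m-2}\sum_{q\le R_1}\mathfrak a(q)\int_{|t|\le R_1}\iint w_1(\x)w_2(\y)e(tF(\x,\y))\,d\x\,d\y\,dt+O(R_1^5X^{m-3}),$$
where
$$\mathfrak a(q)=q^{-m-n}\sum_{\substack{a\bmod q\\\gcd(a,q)=1}}\ \sum_{\x,\y\bmod q}e(aF(\x,\y)/q).$$
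Since $\nabla F\ne\bm0$ on the support of $w_1w_2$, the double integral decays rapidly in $t$, and its integral over $\R$ is $\mathfrak J$.

It remains to show that $\mathfrak a(q)\ll q^{-3+\eps}$, for then $\sum_{q\le R_1}\mathfrak a(q)=\mathfrak S+O(R_1^{-1})$.
For $p\nmid a$ let $T_l$ be the integral of $e(aF/p^l)$ over primitive $\x\in\Z_p^m$ and primitive $\y\in\Z_p^n$.
As $V$ is smooth, $T_l=0$ for $l\ge l_p$, where $l_p=2$ for all but finitely many $p$.
For large $p$, the bound for quadratic Gauss sums in $\y$ and the codimensions of the $Z_\kappa$ give
$$T_1\ll p^{-n}+\sum_{\kappa=0}^np^{-\min(m,n-\kappa)-\kappa/2}\ll p^{-4}.$$
The normalised complete sum modulo $p^k$ is $\sum_{i,j\ge0}p^{-mi-nj}T_{k-2i-2j}$, which is therefore $O(kp^{-4k})$ for every $p$.
The bound for $\mathfrak a(q)$ follows by multiplicativity.
\end{proof}

We are ready to deduce Theorem \ref{main}. Assume first that $n\ge9$.
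Let $N_1(X,Y)$ be the sum of $w_1(\x/X)w_2(\y/Y)$ over the integer pairs which represent points of $U$.
We claim that $N_1(X,Y)\ll X^{m-2}Y^{n-2}$ for all $X,Y>0$, and that
$$N_1(X,Y)=(\mathfrak S\mathfrak J+o(1))X^{m-2}Y^{n-2}\quad\text{as }\min(X,Y)\to\infty .$$
The sum is empty unless $X,Y\ge1$. Let $\xi=10^{-6}$, and suppose that $X\le Y^{1+\xi}$.
The upper bound follows from case (a) of Lemma \ref{boxes}.
The difference $N_0-N_1$ comes from those $\y$ for which $F(\cdot,\y)$ is singular.
This condition defines a closed cone of $\Omega$-measure zero, so the restriction of $w_2$ to it has smooth majorants for which $\mathfrak J$ is arbitrarily small.
Applying the lemma to these majorants gives $N_0-N_1=o(X^{m-2}Y^{n-2})$, as required.
If instead $X>Y^{1+\xi}$, then $Y\le X^{1-\xi/2}$, and we argue in the same way using case (b) with $\x$ and $\y$ interchanged.

Let $N_2(X,Y)$ be the same sum restricted to primitive $\x$ and $\y$.
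By M\"obius inversion and dominated convergence, $N_2(X,Y)\ll X^{m-2}Y^{n-2}$ and
\begin{equation}\label{primitive}
N_2(X,Y)=\left(\frac{\mathfrak S\mathfrak J}{\zeta(m-2)\zeta(n-2)}+o(1)\right)X^{m-2}Y^{n-2}.
\end{equation}
By rescaling, and by approximation from above and below, both statements extend to all continuous non-negative weights with compact support away from the origin.

Let $0<\tau<1$, and take $w_1(\x)=w_0(|\x|)$ and $w_2(\y)=w_0(|\y|)$, where $w_0\ge0$ is continuous, is supported in $[1,1+\tau]$, and satisfies $\int w_0(t)\,dt/t=1$.
By homogeneity, the region $|\x|\le X$, $|\y|\le Y$ has $\Omega$-measure $\sigma_\infty X^{m-2}Y^{n-2}$, so
$$\mathfrak J=(m-2)(n-2)\sigma_\infty(1+O(\tau)).$$
Each rational point has four primitive representatives. Hence $4N(U,B)$ lies between $\Sigma((1+\tau)^{-m-n}B)$ and $\Sigma(B)$, where
$$\Sigma(B)=\iint_{X^{m-2}Y^{n-2}\le B}N_2(X,Y)\,\frac{dX\,dY}{XY}.$$
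The integrand vanishes unless $X,Y\ge1/2$, and the part where $\min(X,Y)$ is bounded contributes $O(B)$. So \eqref{primitive} gives
$$\Sigma(B)=\left(\frac{\mathfrak S\mathfrak J}{\zeta(m-2)\zeta(n-2)}+o(1)\right)\frac{B\log B}{(m-2)(n-2)}.$$
Letting $\tau\to0$, we obtain $N(U,B)=(c_V+o(1))B\log B$.

Suppose finally that $m=n=8$. For each small fixed $\xi>0$, case (b) of Lemma \ref{boxes} gives the asymptotic formula for $N_1$ when $X\le Y^{1-\xi}$ or $Y\le X^{1-\xi}$.
Moreover \eqref{fibre} and Lemma \ref{holder} give $N_1(X,Y)\ll(XY)^{6+\eps}$ for $X\le Y$, and by symmetry for all $X$ and $Y$.
This last bound shows that $N(U,B)\ll B^{1+\eps}$.
It also shows that common divisors larger than $\max(X,Y)^\xi$ are negligible in the M\"obius inversion, so that \eqref{primitive} holds when $X\le Y^{1-3\xi}$ or $Y\le X^{1-3\xi}$.
Restricting $\Sigma(B)$ to these two regions loses a proportion $O(\xi)$ of the main term.
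Letting $\xi\to0$ and $\tau\to0$ gives the lower bound, and completes the proof of Theorem \ref{main}.

\end{document}
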